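\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{define}[subsection]{Definition}
\newtheorem{remark}[subsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\CH}{CH}

\begin{document}

\title[Density of rational equivalence classes]{Density of rational equivalence classes on K3 surfaces and hyperk\"ahler varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on every complex projective K3 surface, the points rationally equivalent to any given point are dense in the classical topology. We prove the same for every point of a smooth projective moduli space of stable objects on a K3 surface, of a hyperk\"ahler variety with two Lagrangian fibrations, and of the variety of lines and the Lehn--Lehn--Sorger--van Straten eightfold of a general cubic fourfold. The main tool is a density theorem for degenerations of abelian varieties inside a smooth projective variety.
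\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a smooth complex projective variety. The \emph{orbit} of a point $x\in X$ is
$$O(x)=\{y\in X : [y]=[x] \text{ in } \CH_0(X)_\Q\}.$$
It is a countable union of closed subvarieties. If $H^1(X,\mathcal O_X)=0$, then $\CH_0(X)$ is torsion free \cite{Ro}, and $O(x)$ is the rational equivalence class of $x$ in the usual sense. On a K3 surface or a hyperk\"ahler variety, Mumford's argument \cite{Mu} shows that the orbit of a very general point is countable. A question usually attributed to Bloch asks whether orbits on a K3 surface are nevertheless dense. We answer it for all projective K3 surfaces and all points, and we answer its analogue for several classes of varieties of higher dimension. Unless stated otherwise, ``dense'' refers to the classical topology.

\begin{thm}\label{main}
Let $X$ be one of the following:
\begin{enumerate}
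\item[(i)] a projective K3 surface;
\item[(ii)] a moduli space of stable sheaves or Bridgeland stable objects on a projective K3 surface, for a primitive Mukai vector and a generic stability condition;
\item[(iii)] a projective hyperk\"ahler manifold, of any deformation type, with two distinct holomorphic Lagrangian fibrations;
\item[(iv)] the variety of lines of a general cubic fourfold, or the associated Lehn--Lehn--Sorger--van Straten eightfold.
\end{enumerate}
Then $O(x)$ is dense in $X$ for every $x\in X$.
\end{thm}

In (iv), ``general'' means outside a proper Zariski closed set of cubics. These varieties form locally complete polarized families, whose very general members have Picard number one.

Maclean \cite{Mac} proved density of orbits on a generic projective K3 surface, by translating by torsion points along curves of genus one. On an arbitrary projective K3 surface, density was known for the orbit defined by the Beauville--Voisin class; see \cite[Sec.\ 2]{Vo15} and the summary in \cite[Sec.\ 2]{Hu}. Torsion translation is also the basic operation in this paper, as it is in Lin's work on Lagrangian fibrations \cite{Lin}. For (i) we need the curves of genus one constructed by Chen and Gounelas \cite{CG}, who used them to prove density of constant cycle curves. Part (ii) follows from (i) and the results of \cite{OG,Vo15,SYZ,MZ}.

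For a sufficiently general point $x$, Theorem \ref{main} is a direct adaptation of Maclean's argument. The difficulty lies in the special points. Such a point may lie only on limits of abelian varieties, and the torsion points of the nearby abelian varieties may all specialize into a small subset of the limit. We show that the orbit still fills a component of the full dimension.

\begin{thm}\label{degen}
Let $X$ be a smooth projective variety, and let $u\colon X\to\PP^N$ be a morphism such that each connected component of each fiber lies in a single orbit. Let $\cW\to T$ be a morphism from an irreducible projective variety onto a smooth curve, whose geometric generic fiber is birational to an abelian variety of dimension $g$. Let $q\colon\cW\to X$ be a morphism such that $u\circ q$ is generically finite on the general fiber.

Then for every $t\in T$ and every $x\in q(\cW_t)$, there is an irreducible component $Z$ of $q(\cW_t)$ such that $\dim u(Z)=g$ and $O(x)\cap Z$ is dense in $Z$.
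\end{thm}

The hypothesis on $u$ holds if $u$ is an embedding. Other choices of $u$ let us control the position of $Z$, and in this way Theorem \ref{degen} quickly gives (i) and (iii). For (iv) we also use Voisin's self-map, together with a comparison of degrees modeled on the non-periodicity argument of Amerik and Voisin \cite[Sec.\ 2]{AV}. We make no claim about special cubic fourfolds, or about hyperk\"ahler varieties in general.

\subsection*{Outline}
Section \ref{families} explains how density spreads along a covering family. We prove Theorem \ref{degen} in Section \ref{limits}. Section \ref{k3} contains the proofs of the first three parts of Theorem \ref{main}, and Section \ref{cubic} treats cubic fourfolds.

\section{Orbits and covering families}\label{families}

From now on, Chow groups have rational coefficients. We use three standard facts. First, $\CH_0$ is a birational invariant of smooth projective varieties. Second, the locus where two algebraic families of zero-cycles are rationally equivalent is a countable union of closed subsets. In particular, an equivalence that holds on a Zariski dense open set of parameters holds everywhere. Third, under a dominant morphism of irreducible varieties, images and preimages of dense sets are dense. For preimages, this holds because the morphism is open on a Zariski dense open set.

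\begin{lemma}\label{basic}
The class of smooth projective varieties in which every orbit is dense contains the abelian varieties, and is closed under products and under images by dominant rational maps.
\end{lemma}

\begin{proof}
Let $A$ be an abelian variety and $\tau\in A$ a torsion point. By \cite{Bl}, the element $[\tau]-[0]$ is nilpotent in the Pontryagin algebra $\CH_0(A)$. Thus $[\tau]$ is a unipotent element of finite order in a $\Q$-algebra, so $[\tau]=[0]$. Translating gives
\begin{equation}\label{torsion}
[a+\tau]=[a]\qquad\text{for all } a\in A,
\end{equation}
and torsion points are dense. For products, note that $O(x)\times O(y)\subset O(x,y)$. A surjective morphism sends orbits into orbits. Under a birational morphism of smooth projective varieties, the preimage of an orbit is an orbit. The last assertion follows by resolving the rational map.
\end{proof}

\begin{define}
A \emph{covering family} of a smooth projective variety $X$ is a diagram
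$$B\xleftarrow{\ p\ }\cA\xrightarrow{\ q\ }X$$
of surjective morphisms of irreducible projective varieties, where $\cA$ is smooth, $q$ is generically finite, and the geometric generic fiber of $p$ is irreducible. Its \emph{members} are the sets $q(\cA_b)$. The family is \emph{abelian} if the geometric generic fiber of $p$ is birational to an abelian variety.
\end{define}

We fix a smooth dense Zariski open set $B^\circ\subset B$ over which $p$ is smooth with irreducible fibers. For an abelian family, we also require these fibers to be birational to abelian varieties.

\begin{lemma}\label{spread}
Consider an abelian covering family and an orbit $O\subset X$. Let $V\subset p^{-1}(B^\circ)$ be an irreducible locally closed subvariety in which $q^{-1}(O)$ is dense, and let $C$ be the closure of $p(V)$ in $B^\circ$. Then $q^{-1}(O)$ is dense in $p^{-1}(C)$. In particular, if $V$ dominates $B$, then $O$ is dense in $X$.
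\end{lemma}

\begin{proof}
The fiber $\cA_b$ meets $q^{-1}(O)$ for a dense set of $b\in C$. For each such $b$, the intersection contains an orbit of $\cA_b$, so it is dense in $\cA_b$ by Lemma \ref{basic}. Finally, $p^{-1}(C)\to C$ is smooth, hence open.
\end{proof}

We will iterate this construction. Suppose we are given finitely many covering families, and a dense Zariski open set $U\subset X$ such that each $q$ is finite \'etale over $U$ and satisfies $q^{-1}(U)\subset p^{-1}(B^\circ)$. Let $Z\subset X$ be an irreducible closed subvariety meeting $U$. Choose one of the families and a component $V$ of $q^{-1}(Z\cap U)$, and let $C$ be the closure of $p(V)$ in $B^\circ$. The closure of $q(p^{-1}(C))$ is irreducible and contains $Z$. We call it an \emph{enlargement} of $Z$.

The next lemma is a form of Campana's quotient construction \cite{Ca}. We include a proof because we need it for all points of a Zariski open set.

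\begin{lemma}\label{chains}
Given a set of covering families of $X$, let $\cF$ be the smallest foliation to which the general member of each family is tangent. There are finitely many of the families and an open set $U$ as above with the following property: for every $x\in U$, a finite sequence of enlargements leads from $\{x\}$ to the closure of the leaf of $\cF$ through $x$. In particular, $\cF$ is the foliation defined by a rational fibration of $X$.
\end{lemma}

\begin{proof}
Finitely many families suffice to generate $\cF$. On a small ball in $U$, each local inverse of each $q$ transports the fibers of $p$ to a foliation of the ball. After shrinking $U$, the vector fields tangent to these local foliations, together with their iterated brackets, span the subbundle $\cF|_U$ at every point.

Suppose that the tangent space of $Z$ at a general point is contained in $\cF$. We claim that the same holds for an enlargement. Near a general point of $V$, the foliation $q^*\cF$ contains the fibers of $p$, so it is pulled back from a local foliation on $B^\circ$. The variety $C$ is tangent to the latter. Hence $p^{-1}(C)$ is tangent to $q^*\cF$ on a non-empty open set, and the claim follows because $p^{-1}(C)$ is irreducible.

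Starting from $\{x\}$, enlarge until no enlargement increases the dimension. The resulting variety $Z$ contains the leaves of all the local foliations through each point of $Z\cap U$. So the vector fields above, and therefore their brackets, are tangent to $Z$. Together with the claim, this shows that $Z$ is the closure of the leaf through $x$. A foliation whose general leaves are algebraic comes from a rational fibration \cite[Lem.\ 3.2]{AD}.
\end{proof}

\section{Limits of abelian varieties}\label{limits}

We recall Mumford's degenerations, in the projective form constructed by K\"unnemann \cite[Secs.\ 3--4]{Ku}. Let $A$ be an abelian variety over the function field of a smooth projective curve $T$, and let $t\in T$. After a finite base change, $A$ has a model $\cP\to T$, with $\cP$ smooth and projective, that has the following properties.
\begin{itemize}
\item The fiber $\cP_t$ is connected, and its components $P_j$ are smooth.
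\item The identity component $G$ of the fiber over $t$ of the N\'eron model is an extension of an abelian variety $A_0$ by a torus.
\item The group $G$ acts on $\cP_t$ with finitely many orbits, and each $P_j$ contains a dense free $G$-orbit.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{degen}]
A finite base change preserves the hypotheses and does not change $q(\cW_t)$. We may therefore assume that $\cW$ is birational over $T$ to a model $\cP$ as above. Choose a smooth projective variety $\cV$ with birational morphisms $\beta\colon\cV\to\cP$ and $\cV\to\cW$ over $T$, such that the fiber
$$\cV_t=\sum_i m_iF_i$$
has simple normal crossing support. We continue to write $q$ for the map $\cV\to X$. Note that $q(\cV_t)=q(\cW_t)$.

We first describe the classes of the points of $q(\cV_t)$. The dense $G$-orbit of $P_j$ gives a rational map $a_j\colon P_j\dashrightarrow A_0$, well defined up to translation. It is a morphism since $P_j$ is smooth, and it is $G$-equivariant. As $P_j$ is birational over $A_0$ to the product of $A_0$ and a projective space, $a_{j*}$ is an isomorphism on $\CH_0$. The composition
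$$\CH_0(A_0)\cong\CH_0(P_j)\longrightarrow\CH_0(\cP)\cong\CH_0(\cV)\xrightarrow{\ q_*\ }\CH_0(X)$$
is induced by a correspondence. Let $c_j\colon A_0\to\CH_0(X)$ be its restriction to points. Then $[q(v)]=c_j(a_j\beta(v))$ whenever $\beta(v)\in P_j$.

On $P_j\cap P_k$, the map $a_j-a_k$ is $G$-invariant. It takes finitely many values, so it is constant on each connected component. Each such component is $G$-stable, and hence maps onto $A_0$. Therefore $c_j$ is a translate of $c_k$ whenever $P_j$ meets $P_k$. Since $\cP_t$ is connected, we may translate the maps $a_j$ so that all the $c_j$ are equal to one map $c$.

Let $A_1\subset A_0$ be the largest abelian subvariety whose translations preserve $c$. Put $\bar A=A_0/A_1$ and $r=\dim\bar A$. Then $c$ descends to a map $\bar c\colon\bar A\to\CH_0(X)$. Using a multisection of $A_0\to\bar A$, we see that $\bar c$ is again induced by a correspondence. It is not invariant under any non-zero abelian subvariety. For each $i$, choose $j$ with $\beta(F_i)\subset P_j$, and let $\alpha_i\colon F_i\to\bar A$ be induced by $a_j\beta$. We have
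\begin{equation}\label{class}
[q(v)]=\bar c(\alpha_i(v))\qquad\text{for all } v\in F_i.
\end{equation}
On each component of $F_i\cap F_k$, the maps $\alpha_i$ and $\alpha_k$ differ by a translation.

Next we select a component. Let $M$ be an ample divisor on $\bar A$, and put $M_i=\alpha_i^*M$. These divisors are nef, and $M_i$ and $M_k$ are numerically equivalent on $F_i\cap F_k$. For divisor classes $D_1,\dots,D_{g-r}$ on $\cV$, define
$$\Phi(D_1,\dots,D_{g-r})=\sum_i m_i\,(M_i^r\cdot D_1\cdots D_{g-r})_{F_i}.$$
For $i\neq k$, the $i$-th term of $\Phi(F_k,D_2,\dots,D_{g-r})$ is an intersection number on $F_i\cap F_k$, and can equally be computed on $F_k$. Consequently
$$\Phi(F_k,D_2,\dots,D_{g-r})=\Big(M_k^r\cdot\Big(\sum_i m_iF_i\Big)\cdot D_2\cdots D_{g-r}\Big)_{F_k}=0.$$
Thus $\Phi$ depends only on the restrictions of its arguments to the generic fiber of $\cV\to T$.

Let $L$ be ample on $\cV$. We have $\Phi(L,\dots,L)>0$, because the strict transform of any $P_j$ maps onto $\bar A$. Let $H$ be the pullback of the hyperplane class under $uq$. It is nef on $\cV$ and big on the generic fiber. For some $n>0$, the class $nH-L$ therefore agrees on the generic fiber with an effective divisor $E$ that has no vertical component. Since $E$ contains no $F_i$, we have $\Phi(E,D_2,\dots,D_{g-r})\geq0$ for all nef classes $D_2,\dots,D_{g-r}$. Replacing $L$ by $nH$ in one argument at a time gives
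$$n^{g-r}\,\Phi(H,\dots,H)\geq\Phi(L,\dots,L)>0.$$
(If $r=g$, then $\Phi$ is a positive number and there is nothing to replace.) Hence there is an index $i$ with $(M_i^r\cdot H^{g-r})_{F_i}>0$. For this $i$, the map $\alpha_i$ is surjective, and
$$(\alpha_i,uq)\colon F_i\longrightarrow\bar A\times\PP^N$$
is generically finite onto its image.

We claim that $uq$ alone is generically finite on $F_i$. Otherwise $F_i$ is swept out by an algebraic family of irreducible curves contracted by $uq$. The general such curve is not contracted by $\alpha_i$. Its image under $q$ lies in a connected component of a fiber of $u$, hence in one orbit. By \eqref{class}, the images of these curves under $\alpha_i$ form a family of curves sweeping out $\bar A$, on each of which $\bar c$ is constant. By Lemma \ref{invariance} below, this contradicts the choice of $A_1$.

So $Z=q(F_i)$ satisfies $\dim Z=\dim u(Z)=g$, and in particular it is a component of $q(\cW_t)$. By \eqref{class}, we have $[x]=\bar c(a)$ for some $a\in\bar A$. By \eqref{torsion} and \eqref{class}, the map $q$ sends the set $\alpha_i^{-1}(a+\bar A_{\mathrm{tors}})$ into $O(x)$. This set is dense in $F_i$ because $\alpha_i$ is surjective. Therefore $O(x)\cap Z$ is dense in $Z$.
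\end{proof}

\begin{lemma}\label{invariance}
Let $A$ be an abelian variety and let $c\colon A\to\CH_0(X)$ be induced by a correspondence. Suppose that $A$ is swept out by an algebraic family of curves, on each of which $c$ is constant. Then $c$ is invariant under a non-zero abelian subvariety of $A$.
\end{lemma}

\begin{proof}
Consider all covering families of $A$ such that $c$ is constant on each member, and let $\cF$ be the foliation they generate. Cutting down the base of the given family of curves produces such a family, so $\cF\neq0$. By \eqref{torsion}, the set of these families is stable under torsion translations. Thus $\cF$, viewed as a rational map from $A$ to a Grassmannian of subspaces of $T_0A$, is invariant under a Zariski dense subgroup. It is therefore constant. Its leaves are algebraic by Lemma \ref{chains}, so they are the cosets of a non-zero abelian subvariety $A'$.

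If $c$ is constant on a subvariety, then it is constant on every enlargement of it. By Lemma \ref{chains}, we get $c(a+a')=c(a)$ for all $a'\in A'$ and all $a$ in a dense Zariski open set. The equality then holds for all $a$.
\end{proof}

\section{K3 surfaces, moduli spaces and Lagrangian fibrations}\label{k3}

\begin{prop}\label{through}
Let $X$ have an abelian covering family with fibers of dimension $g$. Let $u\colon X\to\PP^N$ be generically finite onto its image, and suppose that each connected component of each fiber of $u$ lies in a single orbit. Then for every $x\in X$, there is an irreducible subvariety $Z$, contained in a member of the family, such that $\dim Z=\dim u(Z)=g$ and $O(x)\cap Z$ is dense in $Z$.
\end{prop}

\begin{proof}
Choose an irreducible curve in $\cA$ through a point of $q^{-1}(x)$ and a general point of $\cA$, and let $T$ be its normalization. Let $\cW$ be the unique component of $\cA\times_BT$ that dominates $T$. It contains the tautological section, so $x\in q(\cW_t)$ for some $t$. Since the curve passes through a general point, $uq$ is generically finite on the general fiber of $\cW\to T$. Now apply Theorem \ref{degen}.
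\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(i)]
By \cite[Thm.\ A]{CG}, the surface $X$ contains an integral curve $C$ of geometric genus one with $C^2>0$, whose normalization moves in a non-isotrivial family of smooth genus one curves mapping to $X$. Compactifying, we obtain an abelian covering family over a curve $B$, with $q_*[\cA_b]=[C]$. The ramification divisor of $q$ is a canonical divisor of $\cA$. It has degree zero on the fibers of $p$, so it is vertical. Hence $q$ contracts no curve that dominates $B$.

The divisor $C$ is big and nef. A multiple of it defines a birational morphism $u$ which contracts only $(-2)$-curves, so each fiber of $u$ lies in one orbit. Given $x\in X$, Proposition \ref{through} provides a curve $Z$ with $C\cdot Z>0$ in which $O(x)$ is dense. Since $q^*Z\cdot\cA_b>0$, some component $V$ of $q^{-1}(Z)$ dominates $B$. It is not contracted, so it also dominates $Z$. Therefore $q^{-1}(O(x))$ is dense in $V$, and Lemma \ref{spread} finishes the proof.
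\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
Let $M$ be such a moduli space on a K3 surface $S$, of dimension $2n$. By (i), we may assume $n\geq2$. Let $c_S$ be the Beauville--Voisin class. We use two results.

First, there are an integer $k$ and an irreducible closed subvariety $R\subset M\times S^{[n]}$, mapping onto both factors, such that $c_2(\mathcal E)=[\xi]+kc_S$ for all $(\mathcal E,\xi)\in R$. This is \cite[Sec.\ 2.2]{SYZ}, which builds on \cite{OG,Vo15}. Second, two points $\mathcal E,\mathcal E'\in M$ are rationally equivalent if and only if $c_2(\mathcal E)=c_2(\mathcal E')$ in $\CH_0(S)$ \cite{MZ}.

Ordering the points of $\xi$, we obtain an irreducible projective variety $R'$ mapping onto both $M$ and $S^n$. Given $\mathcal E\in M$, choose a point of $R'$ above it, with image $(x_1,\dots,x_n)\in S^n$. The set $O(x_1)\times\dots\times O(x_n)$ is dense in $S^n$ by (i), so its preimage in $R'$ is dense. The image of this preimage in $M$ is dense, and by the two results above it lies in $O(\mathcal E)$.
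\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(iii)]
Let $\dim X=2n$, let $f_i\colon X\to B_i$ for $i=1,2$ be the fibrations, and let $\eta_i$ be the pullback of an ample class on $B_i$. The classes $\eta_1$ and $\eta_2$ are nef, isotropic for the Beauville--Bogomolov form, and not proportional. Their sum has positive square, so $(\eta_1+\eta_2)^{2n}>0$ by the Fujiki relation. Hence
$$u=(f_1,f_2)\colon X\longrightarrow B_1\times B_2\subset\PP^N$$
is generically finite. Let $X\to\bar X$ be the birational morphism in its Stein factorization. Since $K_X$ is trivial, $\bar X$ has canonical singularities. The fibers of a resolution of such a variety are rationally chain connected \cite[Cor.\ 1.5]{HM}. So $u$ satisfies the hypotheses of Proposition \ref{through}.

Each $f_i$ is an abelian covering family with $q=\mathrm{id}$. Given $x\in X$, apply Proposition \ref{through} to $f_1$. We obtain a subvariety $Z$ of a fiber of $f_1$, with $\dim u(Z)=n$, in which $O(x)$ is dense. As $f_1$ is constant on $Z$, we have $f_2(Z)=B_2$. Now apply Lemma \ref{spread} to $f_2$.
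\end{proof}

\begin{remark}
Part (iii) applies whenever $X$ has one Lagrangian fibration and an automorphism of positive entropy, because such an automorphism preserves no rational isotropic line in $\mathrm{NS}(X)$. By Lemma \ref{basic}, the conclusion of Theorem \ref{main} also holds for every smooth projective variety that is rationally dominated by a product of abelian varieties and varieties on the list.
\end{remark}

\section{The variety of lines on a cubic fourfold}\label{cubic}

Let $Y\subset\PP^5$ be a general cubic fourfold and $F$ its variety of lines. Write $\sigma$ for the symplectic form on $F$. Let $h$ and $\Delta$ be the first and second Chern classes of the dual of the tautological rank two bundle. Put
$$N=\{x\in F : O(x)\text{ is not dense in }F\}.$$
This is a union of orbits, and we must show that it is empty.

\begin{prop}\label{open}
The set $N$ is not Zariski dense in $F$. If it is non-empty, its Zariski closure has dimension at least two.
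\end{prop}

\begin{proof}
The lines in a general hyperplane section of $Y$ with three nodes form a surface birational to an abelian surface. These surfaces move in a two-dimensional family which sweeps out $F$ \cite[Secs.\ 1--2]{AV}. So $F$ has an abelian covering family with $g=2$. The second assertion follows from Proposition \ref{through}, with $u$ the Pl\"ucker embedding.

Let $\cF$ be the foliation generated by this family. Suppose first that $Y$ is very general, so that $\mathrm{Pic}(F)=\Z h$. If $\cF\neq T_F$, then Lemma \ref{chains} gives a rational fibration of $F$ whose general fiber has dimension two or three and is swept out by images of abelian surfaces. Such a fiber is not of general type. This contradicts the theorem of Amerik and Campana \cite[Thm.\ 2.1]{AC}: on a projective manifold with trivial canonical bundle and N\'eron--Severi group $\Z$, the general fiber of a non-trivial rational fibration is of general type. Hence $\cF=T_F$.

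The equality $\cF=T_F$ says that finitely many iterated brackets of vector fields span the tangent space at a general point. The covering family and this condition spread out from the geometric generic cubic to a dense Zariski open set of cubics. So $\cF=T_F$ for general $Y$.

Let $U$ be as in Lemma \ref{chains} and let $x\in U$. A sequence of enlargements leads from $\{x\}$ to $F$. By Lemma \ref{spread}, the orbit $O(x)$ is dense in each variety of the sequence. Thus $N\cap U=\emptyset$.
\end{proof}

To eliminate the remaining points we use Voisin's map $\phi\colon F\dashrightarrow F$ \cite{Vo04}. It sends a general line to the residual line in the plane tangent to $Y$ along it, and it satisfies $\phi^*\sigma=-2\sigma$. We recall some facts from \cite{Am}. The indeterminacy locus of $\phi$ is the smooth surface $\Sigma$ of lines of the second type, and $\sigma|_\Sigma\neq0$. Let $\pi\colon\widetilde F\to F$ be the blow-up of $\Sigma$, with exceptional divisor $E$. Then $\psi=\phi\circ\pi$ is a morphism, \'etale outside $E$, with $\psi^*h=7\pi^*h-3E$. Writing $\phi^*=\pi_*\psi^*$, we have
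\begin{gather*}
\phi^*h=7h,\qquad \phi^*h^2=4h^2+45\Delta,\qquad \phi^*\Delta=31\Delta,\\
h^4=108,\qquad h^2\Delta=45,\qquad \Delta^2=27.
\end{gather*}

For very general $Y$, the algebraic classes in $H^4(F,\Q)$ are spanned by $h^2$ and $\Delta$, and those in $H^6(F,\Q)$ by $h^3$. Since $\phi_*$ is adjoint to $\phi^*$, the formulas above give
\begin{equation}\label{push}
\phi_*h^3=7h^3,\qquad \phi_*h^2=4h^2+45\Delta.
\end{equation}
Indeed, both sides of the second equation have product $2457$ with $h^2$ and $1395$ with $\Delta$. By deformation, \eqref{push} holds in cohomology for general $Y$.

The variety of pairs consisting of a cubic and a line of the second type on it is a bundle of irreducible determinantal varieties over the Grassmannian, so it is irreducible. Monodromy therefore acts transitively on the components of $\Sigma$, and $\sigma$ is non-zero on each of them. It follows that $\psi$ contracts no component of $E$. Indeed, at a general point of such a component, the kernel of $\psi^*\sigma|_E=-2\pi^*\sigma|_E$ is the tangent line to the fiber of $\pi$. If the component were contracted, these fibers would be contracted too. But $\psi^*h$ has degree three on them.

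\begin{lemma}\label{total}
We have $\pi^{-1}(N)=\psi^{-1}(N)$.
\end{lemma}

\begin{proof}
Shen and Vial show that $\phi^*$ acts diagonalizably on $\CH_0(F)$, with eigenvalues $16$, $-8$ and $4$ \cite[Sec.\ 21]{SV}. The map $\pi_*$ is an isomorphism on $\CH_0$, and $\psi_*\psi^*$ is multiplication by $\deg\psi=16$. Hence $\psi_*$ is also an isomorphism on $\CH_0$. For every $y\in\widetilde F$ we conclude that
$$\pi^{-1}\big(O(\pi(y))\big)=O(y)=\psi^{-1}\big(O(\psi(y))\big).$$
So $O(\pi(y))$ is dense if and only if $O(\psi(y))$ is dense.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(iv)]
Suppose that $N\neq\emptyset$. By Proposition \ref{open}, its Zariski closure has dimension $k\in\{2,3\}$. Let $Z_1,\dots,Z_s$ be the components of dimension $k$, and consider the cycle $Z=Z_1+\dots+Z_s$. The set $N\cap Z_i$ is Zariski dense in $Z_i$ for each $i$. Let $V$ be an irreducible component of some $\psi^{-1}(Z_i)$. It has dimension at least $k$.

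Suppose first that $V\not\subset E$. Then $\psi$ is \'etale at the general point of $V$. So $V$ has dimension $k$, dominates $Z_i$, and occurs in $\psi^*Z_i$ with multiplicity one. By Lemma \ref{total}, the set $\pi^{-1}(N)$ is Zariski dense in $V$. Therefore $V$ is the strict transform of one of the $Z_j$.

Suppose next that $V\subset E$. We claim that $\dim V=k$ and $\dim\pi(V)<k$. This is clear if $k=3$, so let $k=2$. Since $\psi$ contracts no component of $E$, we have $\dim V=2$. Assume that $\pi(V)$ is a component $\Sigma'$ of $\Sigma$. Then $\psi^*\sigma=-2\pi^*\sigma$ is non-zero on $V$, so $V$ dominates $Z_i$. By Lemma \ref{total}, the set $N$ is Zariski dense in $\Sigma'$. Applying the lemma again, we find that $N$ is Zariski dense in the divisor $\psi(\pi^{-1}(\Sigma'))$. This contradicts $k=2$ and proves the claim.

The components contained in $E$ thus contribute nothing to $\phi^*Z=\pi_*\psi^*Z$. The strict transform of a given $Z_j$ dominates at most one $Z_i$. It follows that $\phi^*Z$ is a sum of distinct components of $Z$, and so
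$$\phi^*Z\cdot h^k\leq Z\cdot h^k.$$
On the other hand, $\phi^*Z\cdot h^k=Z\cdot\phi_*h^k$. If $k=3$, this equals $7\,Z\cdot h^3$ by \eqref{push}. If $k=2$, it equals $4\,Z\cdot h^2+45\,Z\cdot\Delta$, and $Z\cdot\Delta\geq0$ because $\Delta$ is a Chern class of a globally generated bundle. Since $Z\cdot h^k>0$, both cases are impossible. Hence $N=\emptyset$.

Finally, the Lehn--Lehn--Sorger--van Straten eightfold of $Y$ receives a dominant rational map from $F\times F$ \cite[Prop.\ 4.8]{Vo16}. All of its orbits are dense by Lemma \ref{basic}.
\end{proof}

\end{document}
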